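\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{define}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sign}}

\begin{document}

\title{Anosov flows in finite covers of graph manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent{\bf Abstract} $-$
We prove that every closed, non geometric graph manifold has a finite cover carrying an Anosov flow. There is a finite cover carrying a contact Anosov flow if and only if an inhomogeneous form of the Buyalo--Kobelskii equation can be solved. This is the case for all virtually fibered and all nonpositively curved graph manifolds, but not in general. We obtain manifolds which have Anosov flows, while none of their finite covers has an $\R$-covered one.}

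\section{Introduction}

Which closed $3$-manifolds carry an Anosov flow after passing to a finite cover? In the non hyperbolic geometries the answer is classical. It is positive for Sol and $\widetilde{SL}_2$, because of suspensions and geodesic flows, and negative otherwise \cite{PT,Gh}. For recent progress on fibered hyperbolic manifolds see \cite{BBMY}. Here we answer the question for graph manifolds, and we study the same question for contact Anosov flows.

A lot is known about the flows on a fixed graph manifold. Handel and Thurston \cite{HT} produced the first examples by cutting and regluing geodesic flows. Barbot \cite{Ba1} showed that a generalization of their surgery yields all the $\R$-covered flows, and that some graph manifolds have no Anosov flow. Barbot and Fenley \cite{BF1,BF2} described the flows in Seifert pieces and constructed the totally periodic examples. Clay and Pinsky \cite{CP} found graph manifolds with arbitrarily many flows, and Barthelm\'e and Paulet \cite{BP} proved a finiteness theorem up to finite covers. These results do not say which commensurability classes contain a flow of a given type.

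For fibrations over the circle the corresponding question is understood. Luecke and Wu \cite{LW} found graph manifolds which do not virtually fiber. Virtual fibering and nonpositive curvature are governed by a homogeneous equation on the graph of the torus decomposition \cite{BK,Ne,Sv,BS}. Its coefficients are the intersection numbers of adjacent fibers and certain rational numbers called charges. We show that contact Anosov flows are governed by the same equation, with the Euler characteristics of the base surfaces on the right hand side.

\vskip .1in
\noindent{\bf Main theorem} $-$ Let $M$ be a closed, orientable, non geometric graph manifold.
\begin{itemize}
\item[i)] Some finite cover of $M$ carries an Anosov flow.
\item[ii)] Some finite cover of $M$ carries a contact Anosov flow if and only if equation (\ref{eq}) below has a virtual solution. The same condition characterizes the existence of a finite cover with an $\R$-covered Anosov flow.
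\item[iii)] The condition holds if $M$ is virtually fibered, if $M$ is nonpositively curved, if some charge is zero, or if all the charges have the same sign.
\item[iv)] The condition fails if the charges are all large and take both signs.
\end{itemize}

Theorem \ref{main} makes iii) and iv) precise. Unlike virtual fibering, the condition is sensitive to the genus of the pieces. For example let $\Sigma_1,\Sigma_2$ have positive genus and one boundary circle. Let $s_i,f_i$ be the boundary circle and the fiber of $\Sigma_i\times S^1$, and glue these two manifolds so that $f_2=s_1+f_1$ and $f_1=s_2-f_2$. The result has a finite cover with a contact Anosov flow if and only if $\Sigma_1$ and $\Sigma_2$ have different genus.

Part i) is obtained by combining the construction of \cite{BF1} with a choice of cover and of fat graphs. Most of the work is in the other parts.

\section{Previous results and definitions}

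In this article a {\em graph manifold} is a closed, connected, oriented, irreducible $3$-manifold which is not geometric, and whose torus decomposition has only Seifert pieces. We call it {\em simple} if every piece is a product $M_v=\Sigma_v\times S^1$, with $\Sigma_v$ orientable of positive genus. Every graph manifold has a simple finite cover \cite{LW,KL}, and finite covers of simple manifolds are simple. Anosov flows lift to finite covers, and so do the properties of being contact or $\R$-covered. Hence we may assume that $M$ is simple, and we do so from now on.

\subsection{Charges}

The pieces are the vertices, and the tori are the edges, of a connected graph. Let $\partial v$ be the set of boundary tori of $M_v$, which we view as half edges. For $h\in\partial v$ let $\bar h$ be the other side of the same torus $T_h$, and let $u(h)$ be the vertex containing $\bar h$. We allow $u(h)=v$.

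Orient $\Sigma_v$ and the fiber $f_v$ so that the product orientation is that of $M$, and put $x_v=-\chi(\Sigma_v)>0$. Let $s_h\in H_1(T_h)$ be the oriented boundary circle of $\Sigma_v$. The fiber on the other side of $T_h$ has class $b_hs_h+c_hf_v$, with $b_h=b_{\bar h}\neq0$. The {\em charge} of $v$ is
$$k_v=\sum_{h\in\partial v}c_h/b_h.$$
Reversing the orientation of $M$ changes the sign of all the charges.

A {\em system} on $M$ is a collection $l=(l_v)$ of rational numbers. It determines classes $\beta_h=\beta_{\bar h}\in H^1(T_h;\Q)$, taking the values $l_v$ and $l_{u(h)}$ on the two fibers. The system is {\em integral} if all these classes are integral. Put
$$D_v(l)=-\sum_{h\in\partial v}\beta_h(s_h)=k_vl_v-\sum_{h\in\partial v}\frac{l_{u(h)}}{b_h}.$$
We say that $l$ is a {\em solution} if no $l_v$ is zero and there is $\eps=\pm1$ so that
\begin{equation}\label{eq}
D_v(l)=\eps\,x_v\sgn(l_v)\qquad\text{for all }v.
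\end{equation}
Reversing the orientations of both $\Sigma_v$ and $f_v$ changes the signs of $l_v$ and $D_v(l)$. So being a solution is a property of the classes $\beta_h$. Reversing the orientation of $M$ changes $\eps$.

\begin{define}\label{virt}
A {\em virtual solution} of (\ref{eq}) is a sign $\eps$ together with finitely supported probability measures $\mu_v$ on $\Q^*$ and $\pi_h$ on $\Q^*\times\Q^*$, with rational weights, satisfying the following. Exchanging the coordinates takes $\pi_h$ to $\pi_{\bar h}$. The first marginal of $\pi_h$ is $\mu_v$ for every $h\in\partial v$. For every $l$ in the support of $\mu_v$,
\begin{equation}\label{veq}
k_v\,l-\sum_{h\in\partial v}\frac{\E_h(l'\,|\,l)}{b_h}=\eps\,x_v\sgn(l),
\end{equation}
where $\E_h(l'\,|\,l)$ is the $\pi_h$-average of the second coordinate given that the first is $l$.
\end{define}

\subsection{Anosov flows}

An Anosov flow is {\em $\R$-covered} if the leaf space of its weak stable foliation in the universal cover is a line \cite{Fe}. It is {\em contact} if it is the Reeb flow of a contact form. Contact Anosov flows are $\R$-covered \cite{Ba2}. Marty \cite{Ma} proved a converse up to orbit equivalence for flows with orientable foliations which are not suspensions. We will not need it.

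A {\em Birkhoff torus} is a torus made of annuli which are bounded by closed orbits and have interior transverse to the flow.

\begin{theorem}[Barbot \cite{Ba1}, see also \cite{BF2}]\label{barbot}
Let $\Phi$ be an $\R$-covered Anosov flow with transversely orientable foliations on a simple graph manifold. The tori of the decomposition are homotopic to Birkhoff tori, embedded and disjoint away from their closed orbits, with the following property. On each piece obtained by cutting along them, $\Phi$ is orbit equivalent to a finite cover of the geodesic flow of a compact hyperbolic $2$-orbifold with geodesic boundary.
\end{theorem}

The Seifert fibration of $\Sigma_v\times S^1$ is unique. So after replacing the orbifold by a cover, the piece is a fiberwise cover of the unit tangent bundle $T_1\Sigma_v$.

Suppose now that the tori of a simple graph manifold are given transverse orientations. Then each boundary circle of $\Sigma_v$ is either incoming or outgoing. We call a spine of $\Sigma_v$ {\em good} if it is a bipartite graph, all its vertices have valence four, and each edge faces an incoming circle on one side and an outgoing circle on the other.

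\begin{theorem}[Barbot and Fenley {\cite[Theorem I and \S8]{BF1}}]\label{bf}
If every $\Sigma_v$ has a good spine, then the manifold carries an Anosov flow.
\end{theorem}

This is a special case of their construction with admissible fat graphs. Since the spine is bipartite, each boundary circle runs over an even number of edges and the associated circle bundle is $\Sigma_v\times S^1$. Valence four makes the vertical orbits non singular. The gluing maps may lie in any isotopy class which does not match the fibers.

We will also use a standard test for hyperbolicity \cite{Le,Wo}. Let $X$ be a nonsingular vector field on a closed manifold $N$. Suppose that $TN/\R X$ has a continuous nondegenerate quadratic form which is strictly increasing along every nonzero orbit of the linearized flow. Then $X$ is Anosov.

\section{The equation and $\R$-covered flows}

This section puts Barbot's description in numerical form. Let $\Sigma$ be an oriented hyperbolic surface with geodesic boundary. On a boundary torus of $T_1\Sigma$, or of a fiberwise cover, let $r$ be arc length along the oriented boundary and let $\theta\in\R/2\pi\Z$ be the angle from its tangent. The boundary orientation is $dr\wedge d\theta$. The geodesic flow enters where $0<\theta<\pi$, and the curves $\theta=0,\pi$ are closed orbits. By the Poincar\'e--Hopf theorem, integers $n_h$ are the winding numbers of $\theta$ along the boundary for some unit vector field on $\Sigma$ if and only if $\sum n_h=-\chi(\Sigma)$.

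\begin{proposition}\label{necessary}
If a simple graph manifold carries an $\R$-covered Anosov flow, then (\ref{eq}) has a solution on some finite cover.
\end{proposition}

\begin{proof}
Pass to a cover where the foliations are transversely orientable and apply Theorem \ref{barbot}. Orient $\Sigma_v$ arbitrarily, and orient $f_v$ in the direction of increasing $\theta$. The product orientation of the piece does not depend on this choice.

We first show that these orientations fit together. At $\theta=0$ the closed orbit has direction $\partial_r$ and the entering annulus lies in the direction $\partial_\theta$. At $\theta=\pi$ both signs are reversed. So at each closed orbit of the boundary, the boundary orientation is given by the flow direction followed by the direction of the entering annulus. An annulus which is entering for one side of a torus is exiting for the other side. Hence the two sides induce opposite orientations on the torus, as required. We use the resulting orientation of the manifold.

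Let $\beta_h$ be the class of $d\theta/2\pi$ on $T_h$. Then $\beta_h(f_v)$ is the degree of the fiberwise cover, and it is the same positive integer for all $h\in\partial v$. A section of the piece projects to a unit vector field, so $\sum_{h\in\partial v}\beta_h(s_h)=x_v$.

The class $2\beta_h$ is dual to the union of the closed orbits in $T_h$, oriented in parallel. This description does not refer to a side of the torus, so $\beta_{\bar h}=\pm\beta_h$. These signs define a class in the first cohomology of the graph with $\Z/2$ coefficients. Pass to a cover of degree at most two which kills it. Changing the orientation of $\Sigma_v$ changes the sign of $\beta_h$ for all $h\in\partial v$, so we can now arrange that $\beta_{\bar h}=\beta_h$ everywhere. This is a solution with $\eps=-1$.
\end{proof}

In the converse the shear is that of Handel and Thurston \cite{HT}, and the correction of the contact form is that of Foulon and Hasselblatt \cite{FH}. The shear may have either sign, as in Salmoiraghi's work on surgery along simple geodesics \cite{Sa}.

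\begin{proposition}\label{construct}
If (\ref{eq}) has an integral solution on a simple graph manifold $N$, then $N$ carries a contact Anosov flow.
\end{proposition}

\begin{proof}
Choose the orientations so that $\eps=-1$ and all $l_v>0$. Then the $l_v$ are integers and $\sum_{h\in\partial v}\beta_h(s_h)=x_v$.

\vskip .08in
\noindent{\bf The pieces.} Let $\delta>0$ be small. Give $\Sigma_v$ a hyperbolic metric in which every boundary circle is a geodesic of length $\delta/l_v$. Choose a unit vector field $V$ on $\Sigma_v$ with winding numbers $\beta_h(s_h)$. Map $\Sigma_v\times\R/\Z$ to $T_1\Sigma_v$ by sending $(p,t)$ to $V(p)$ rotated by $2\pi l_vt$. Pull back the geodesic vector field $X$ and the Liouville form $\alpha_v$. On $T_h$ we have $[d\theta]=2\pi\beta_h$ and $\alpha_v=\cos\theta\,dr$. By the collar lemma, for $\delta$ small the boundary circles have disjoint collars of width $2$. In particular an orbit which enters a piece stays in it for time more than $1$.

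\vskip .08in
\noindent{\bf The gluing.} For each torus choose a side $h\in\partial v$. Write $(r,\theta)$ and $(\bar r,\bar\theta)$ for the coordinates on the sides $h$ and $\bar h$. The class $[dr]$ takes the value $\delta/l_v$ on $s_h$ and zero on $f_v$. Hence $[dr]\cup\beta_h$ evaluates to $\delta$ on $T_h$. In the same way $[d\bar r]\cup\beta_h$ evaluates to $-\delta$, because the orientation is opposite. It follows that
$$[d\bar r]=-[dr]+\delta\sigma[d\theta]$$
for a real number $\sigma$ which does not depend on $\delta$.

Fix a smooth function $\psi$ on $\R/2\pi\Z$ with average $1$, supported in $(\pi/4,3\pi/4)$, so that $\psi(\pi-\theta)=\psi(\theta)$. A pointwise independent pair of closed $1$-forms on a torus is determined up to isotopy by its periods. So we can isotope the gluing map until it satisfies
\begin{equation}\label{glue}
\bar\theta=\theta+\pi,\qquad d\bar r=-dr+\delta\sigma\psi(\theta)\,d\theta.
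\end{equation}
Outside the support of $\psi$, this map is locally induced by an isometric gluing of the two surfaces. There we use the smooth structure of the unit tangent bundle of the glued surface. Where $0<\theta<\pi$ the flow is transverse to the torus, and we use flow boxes. The two structures agree on the overlap, and $X$ becomes a smooth vector field on $N$.

Let $B_h$ be the flow box swept out in time $0\le t\le1$ by the part of $T_h$ where $\pi/4\le\theta\le3\pi/4$. These boxes lie over the collars, so they are embedded and disjoint. In $B_h$ we extend $r,\theta$ to be constant along orbits. Fix a smooth function $\rho(t)$ which is $1$ near $t=0$ and $0$ near $t=1$.

\vskip .08in
\noindent{\bf The flow is Anosov.} In each piece a vector in $TN/\R X$ is a normal Jacobi field $(J,J')$, and it evolves by $J''=J$. The form $Q=JJ'$ has derivative $J^2+J'^2$. A vector $\xi$ tangent to $T_h$ has $J=-\sin\theta\,dr(\xi)$ and $J'=d\theta(\xi)$. By (\ref{glue}), its coordinates on the other side are
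$$\bar J=J+\kappa J',\qquad \bar J'=J',\qquad\text{where }\kappa=\delta\sigma\psi(\theta)\sin\theta.$$
In $B_h$ replace $Q$ by $(J+\kappa\rho(t)J')J'$. The resulting form is continuous and nondegenerate on all of $N$. Its derivative in $B_h$ is
$$J^2+J'^2+\kappa(\rho'J'^2+2\rho JJ'),$$
which is positive definite when $\delta$ is small. Hence $X$ is Anosov.

\vskip .08in
\noindent{\bf The flow is contact.} By the symmetry of $\psi$, the function $\psi(\theta)\cos\theta$ has a primitive $\eta(\theta)$ supported in $(\pi/4,3\pi/4)$. In $B_h$ we have $\alpha_v=dt+\cos\theta\,dr$. By (\ref{glue}), the Liouville form of the other side is $dt+\cos\theta\,dr-\delta\sigma\,d\eta$ for $t\le0$. So replacing $\alpha_v$ by $\alpha_v-\delta\sigma\,d(\rho\eta)$ in each $B_h$ produces a smooth form $\alpha$ on $N$. The form $d\alpha$ is unchanged, so its kernel is $\R X$. For $\delta$ small, $\alpha(X)=1-\delta\sigma\rho'\eta$ is positive. Therefore $\alpha$ is a contact form. Its Reeb flow is a time change of $X$, and hence it is Anosov.
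\end{proof}

\section{Finite covers}

Let $N\to M$ be a cover of degree $n$, with the orientations of the manifold and of the fibers pulled back. For a piece or a torus $Y$ of $N$, let $n_Y$ be the degree of $Y$ over its image. Let $P$ be a piece over $M_v$, and let $d_P$ be the degree of its base over $\Sigma_v$. Then $x_P=d_Px_v$.

A torus has the same rational cohomology as its finite covers. So we can evaluate the classes $\beta_T$ of a system on $N$ on curves of $M$. Let $\lambda_P$ be their common value on $f_v$, for $T\subset\partial P$. It is a positive multiple of the value of the system at $P$.

\begin{lemma}\label{cover}
Let $P(T)$ be the piece on the other side of $T\subset\partial P$. Then
$$\frac{D_P}{d_P}=k_v\lambda_P-\sum_{h\in\partial v}\frac1{b_h}\sum_{T\subset\partial P\text{ over }h}\frac{n_T}{n_P}\,\lambda_{P(T)}.$$
\end{lemma}

\begin{proof}
If $T$ lies over $h$, then $s_T$ maps to $d_Ts_h+m_Tf_v$ for some integers $d_T,m_T$. The fibers of $T$ and of $P$ cover $f_v$ with the same degree, so $d_T/d_P=n_T/n_P$. For each $h$ the numbers $d_T$ add up to $d_P$. Since $\sum s_T=0$ in $H_1(P)$ and $\sum s_h=0$ in $H_1(M_v)$, we get $\sum m_T=0$. Hence $D_P=-\sum d_T\beta_T(s_h)$. Now substitute $\beta_T(s_h)=(\lambda_{P(T)}-c_h\lambda_P)/b_h$.
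\end{proof}

A system on $N$ defines measures on $M$ by
\begin{equation}\label{measures}
\mu_v=\sum_{P\text{ over }v}\frac{n_P}{n}\,\delta_{\lambda_P},\qquad
\pi_h=\sum_{P\text{ over }v}\ \sum_{T\subset\partial P\text{ over }h}\frac{n_T}{n}\,\delta_{(\lambda_P,\lambda_{P(T)})}.
\end{equation}
They satisfy the symmetry and marginal conditions of Definition \ref{virt}. By Lemma \ref{cover}, the left side of (\ref{veq}) is a weighted average of $D_P/d_P$ over the pieces with $\lambda_P=l$.

Since $\Sigma_v$ has positive genus, for every $m$ it has a connected $m$-fold cover $\Sigma_v^m$ in which each boundary circle lifts to $m$ circles. Take the cyclic cover dual to a nonseparating curve.

\begin{theorem}\label{criterion}
The following are equivalent.
\begin{itemize}
\item[a)] Some finite cover of $M$ carries a contact Anosov flow.
\item[b)] Some finite cover of $M$ carries an $\R$-covered Anosov flow.
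\item[c)] Equation (\ref{eq}) has a virtual solution on $M$.
\end{itemize}
\end{theorem}

\begin{proof}
By \cite{Ba2}, a) implies b). If b) holds, Proposition \ref{necessary} gives a solution on a finite cover, and then (\ref{measures}) is a virtual solution. Now assume c). We take two covers.

\vskip .08in
\noindent{\bf A cover with a solution.} Choose $m\ge2$ so that all the numbers $m\pi_h(l,l')/\mu_v(l)$ are integers, and $m'$ so that all the numbers $m'\mu_v(l)$ are integers. Take $m'\mu_v(l)$ copies of $\Sigma_v^m\times S^1$ and label them $l$. Each copy has $m$ boundary tori over $h$. Give the label $(l,l')$ to $m\pi_h(l,l')/\mu_v(l)$ of them.

In total there are $mm'\pi_h(l,l')$ tori over $h$ labelled $(l,l')$, and the same number over $\bar h$ labelled $(l',l)$. Glue them in pairs by the gluing map of $M$, and let $N$ be a component of the resulting cover. By Lemma \ref{cover} and (\ref{veq}), the labels are a solution on $N$.

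\vskip .08in
\noindent{\bf A cover with an integral solution.} Choose $q$ so that $q\beta_T$ is integral for every torus $T$ of $N$. The base of each piece $P$ has at least two boundary circles, so $H_1(T;\Z/q)$ injects in $H_1(P;\Z/q)$. Hence the cover of $P$ with group $H_1(P;\Z/q)$ induces, on each boundary component over $T$, the cover associated to $qH_1(T)$. The gluing maps lift to these covers. Take enough copies of the covers of the pieces to make the total degrees equal, and glue them. On a component $N'$ of the result, the pullbacks of the $\beta_T$ are integral. They are a solution by Lemma \ref{cover}.

By Proposition \ref{construct}, $N'$ carries a contact Anosov flow.
\end{proof}

If we do not ask for an $\R$-covered flow, there is no condition at all.

\begin{theorem}\label{always}
Every graph manifold has a finite cover carrying an Anosov flow.
\end{theorem}

\begin{proof}
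Glue the manifolds $\Sigma_v^2\times S^1$ to obtain a double cover of $M$. All the vertices of its graph have even valence, so the graph has an Euler circuit. Use the circuit to orient the tori transversely. Each base surface then has genus $g\ge1$, with $p\ge1$ incoming and $p$ outgoing circles, where $g$ and $p$ depend on the piece. Any permutation of the boundary circles is induced by a homeomorphism. By Theorem \ref{bf} it is enough to find one good spine for each pair $(g,p)$.

Put $m=g-1+p\ge p$, and consider the permutations of $\{1,\dots,2m\}$
$$\iota=(1\ 2)(3\ 4)\cdots(2m-1\ \ 2m),$$
$$z=(2\ 3)(4\ 5)\cdots(2p-2\ \ 2p-1)\,(2p\ \ 2p+1\ \cdots\ 2m\ \ 1).$$
They generate a transitive group, and $z$ has $p$ cycles. Define a bipartite fat graph with edges $A_i,B_i$, $1\le i\le2m$, by giving the rotations $\tau$ at the black vertices and $\tau'$ at the white vertices:
$$\tau A_i=B_i,\qquad \tau B_i=A_{\iota(i)},\qquad \tau'B_i=A_{z(i)},\qquad \tau'A_i=B_{z^{-1}\iota(i)}.$$
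Both $\tau^2$ and $\tau'^2$ send $A_i$ to $A_{\iota(i)}$, so every vertex has valence four. The boundary circles correspond to the cycles of $\tau'\tau$, and
$$\tau'\tau A_i=A_{z(i)},\qquad \tau'\tau B_i=B_{z^{-1}(i)}.$$
So the graph is connected, and there are $p$ circles of type $A$ and $p$ of type $B$. A circle of type $A$ runs along $A$ edges towards the black vertices and along $B$ edges towards the white ones. A circle of type $B$ does the opposite. Hence every edge faces one circle of each type. There are $2m$ vertices and $4m$ edges, so the Euler characteristic is $-2m=2-2g-2p$ and the genus is $g$.
\end{proof}

\section{Solving the equation}

When no charge is zero, we use the following quadratic form from \cite{BS}:
$$H(a)=\sum_v|k_v|a_v^2\ -\ \sum_v\ \sum_{h\in\partial v,\ k_vk_{u(h)}>0}\frac{a_va_{u(h)}}{|b_h|}.$$
Say that $M$ is {\em exceptional} if no charge is zero, the charges take both signs, and $H$ is positive definite. Let $w=\max_v\sum_{h\in\partial v}1/|b_h|$, and let $x_{\min},x_{\max}$ be the extreme values of the $x_v$. The next theorem completes the proof of the Main theorem.

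\begin{theorem}\label{main}
Let $M$ be a simple graph manifold.
\begin{itemize}
\item[1)] If $M$ is not exceptional, it has a finite cover with a contact Anosov flow.
\item[2)] If $M$ is virtually fibered or nonpositively curved, it is not exceptional.
\item[3)] If the charges take both signs and $|k_v|\ge w(1+x_{\max}/x_{\min})$ for all $v$, then no finite cover of $M$ carries an $\R$-covered Anosov flow.
\item[4)] Suppose that $M$ has two pieces and one torus, with intersection number $b$, and that $k_1k_2<0$. Then $M$ has a finite cover with a contact, or with an $\R$-covered, Anosov flow if and only if
$$x_1>|k_1b|\,x_2\qquad\text{or}\qquad x_2>|k_2b|\,x_1.$$
\end{itemize}
\end{theorem}

The example in the introduction has $b=k_1=1$ and $k_2=-1$, so it is covered by 4). By 3) or 4), together with Theorem \ref{always}, there are manifolds with Anosov flows none of whose finite covers has an $\R$-covered one.

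We produce virtual solutions by mixing signs, a device which is also used for the homogeneous equation \cite{Ne,Sv,BS}. A {\em balanced pair} consists of real numbers $a_v>0$ and $y_h=y_{\bar h}$ so that, for some sign $\eps$,
\begin{equation}\label{bal}
k_va_v^2-\eps x_va_v=\sum_{h\in\partial v}y_h,\qquad |y_h|\le\frac{a_va_{u(h)}}{|b_h|}.
\end{equation}
It is {\em strict} if all the inequalities are strict.

\begin{lemma}\label{pair}
A rational balanced pair gives a virtual solution. If there is a strict balanced pair with $2k_va_v\ne\eps x_v$ for some $v$, then there is a rational one.
\end{lemma}

\begin{proof}
Put $\gamma_h=b_hy_h/(a_va_{u(h)})\in[-1,1]$. Let $\pi_h$ give mass $(1+\gamma_h)/4$ to each of the points $\pm(a_v,a_{u(h)})$, and mass $(1-\gamma_h)/4$ to each of $\pm(a_v,-a_{u(h)})$. Then $\E_h(l'\,|\,l)=\gamma_ha_{u(h)}\sgn(l)$, and (\ref{veq}) follows from (\ref{bal}).

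For the second statement consider the rational linear map $y\mapsto(\sum_{h\in\partial v}y_h)_v$. If the graph is not bipartite this map is onto. Then every rational vector close to $a$ is part of a rational balanced pair. If the graph is bipartite, with signs $e_v=\pm1$ on the two classes of vertices, the image is the hyperplane orthogonal to $(e_v)$. Then we need rational points close to $a$ on the set
$$S=\{q=\eps L\},\qquad q(a)=\sum e_vk_va_v^2,\qquad L(a)=\sum e_vx_va_v.$$
By hypothesis $S$ is a smooth hypersurface near $a$. If $q$ vanishes on $S$ near $a$, then so does $L$, and $S$ coincides near $a$ with the rational hyperplane $L=0$. Otherwise there are points $a'\in S$ arbitrarily close to $a$ with $q(a')\neq0$. The map $d\mapsto\eps L(d)\,d/q(d)$ is continuous near $a'$, fixes $a'$, and takes rational points to rational points of $S$. In both cases we are done.
\end{proof}

A connected subgraph $C$ is a {\em source} for the sign $\eps$ if the following holds. For all real numbers $p_v$, $v\in C$, and all $R$, there are $a_v>R$ on the vertices of $C$ and $y_h=y_{\bar h}$ on its edges so that
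$$k_va_v^2-\eps x_va_v-p_v=\sum_{h\in\partial v\cap C}y_h,\qquad |y_h|<\frac{a_va_{u(h)}}{|b_h|}.$$

\begin{lemma}\label{source}
If there is a source, then there is a virtual solution.
\end{lemma}

\begin{proof}
Join the vertices outside $C$ to $C$ by a forest rooted at vertices of $C$. Put $y_h=0$ on all edges which are neither in $C$ nor in the forest.

Treat the vertices outside $C$ starting from the leaves. When we reach $v$, the values of $a$ at its children and of $y$ on the edges to them have been chosen. Choose $a_v>0$ so large that the inequalities in (\ref{bal}) are strict on these edges. Then define $y$ on the edge to the parent so that the equation in (\ref{bal}) holds at $v$.

At the end, for $v\in C$ let $p_v$ be the sum of the $y_h$ over the forest edges at $v$. Apply the definition of a source with $R$ large. This gives a strict balanced pair with $2k_va_v\neq\eps x_v$ on $C$, and Lemma \ref{pair} applies.
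\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{criterion} it suffices to work with virtual solutions. For part 1) there are three cases.

\vskip .08in
\noindent\underline{Case 1} $-$ All the charges are nonzero and have the same sign $\eps$.

Then $a_v=x_v/|k_v|$ and $y_h=0$ is a rational balanced pair.

\vskip .08in
\noindent\underline{Case 2} $-$ Some charge $k_v$ is zero.

We show that any edge $h$ at $v$ is a source. If it is a loop, the equation is $2y_h=-\eps x_va_v-p_v$, and the inequality holds for $a_v$ large. Otherwise let $u=u(h)$ and choose $\eps$ with $\eps k_u\le0$. The two equations are equivalent to
$$y_h=-\eps x_va_v-p_v,\qquad x_va_v=|k_u|a_u^2+x_ua_u+\eps(p_u-p_v).$$
As $a_u\to\infty$ we have $a_v\to\infty$ and $|y_h|/(a_ua_v)\to0$.

\vskip .08in
\noindent\underline{Case 3} $-$ No charge is zero and $H$ is not positive definite.

Delete the edges joining charges of opposite signs. Then $H$ fails to be positive definite on some component $C$. Reversing the orientation of $M$ if needed, we may assume that the charges on $C$ are positive. We show that $C$ is a source for $\eps=1$.

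On $C$ the matrix of $H$ is $K-W$, where $K=\operatorname{diag}(k_v)$ and $W$ is nonnegative and irreducible. The spectral radius $\varrho$ of $K^{-1}W$ is at least $1$. For $0<\gamma<1/\varrho$ the matrix $G=(K-\gamma W)^{-1}$ has positive entries. By the Perron--Frobenius theorem all of them tend to infinity as $\gamma\to1/\varrho$. Put $x=(x_v)$, and choose $\gamma$ so that every point of the box
$$\{a:\ \tfrac12Gx\le a\le\tfrac32Gx\}$$
satisfies $a_v>\max(R,2|p_v|/x_v)$ for all $v\in C$. The map $a\mapsto G\big((x_v+p_v/a_v)_v\big)$ sends the box to itself, so it has a fixed point $a$. Put $y_h=\gamma a_va_{u(h)}/|b_h|$. The equations of a source hold, and the inequalities hold because $\gamma<1$.

This proves 1).

\vskip .08in
Part 2) is contained in \cite{BS}, and we recall the reason. Nonpositively curved graph manifolds are virtually fibered \cite{Sv}. Suppose that a finite cover fibers over the circle. Each of its pieces is the mapping torus of a periodic map, so the class of the fibration is nonzero on the Seifert fibers. This class defines a system with $D_P=0$ for all $P$. Hence the measures (\ref{measures}) satisfy (\ref{veq}) with right hand side zero.

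Suppose that no charge is zero, and put $a_v^2=\int l^2\,d\mu_v>0$. Multiply the equation by $\sgn(k_v)\,l$, integrate, and sum over $v$:
$$\sum_v|k_v|a_v^2=\sum_v\sum_{h\in\partial v}\frac{\sgn(k_v)}{b_h}\int ll'\,d\pi_h.$$
The terms of $h$ and $\bar h$ cancel when the two charges have opposite signs. Applying the Cauchy--Schwarz inequality to the other terms gives $H(a)\le0$. This proves 2).

\vskip .08in
For 3) suppose that there is a virtual solution, and let $A$ be the largest value of $|l|$ on the supports of the $\mu_v$. At a vertex where it is attained, (\ref{veq}) gives $|k_v|A\le wA+x_{\max}$. By the hypothesis on the charges, $wA\le x_{\min}$. Now choose $v$ with $\eps k_v<0$, and any $l$ in the support of $\mu_v$. Then (\ref{veq}) gives
$$x_v<x_v+|k_v|\,|l|\le wA\le x_{\min},$$
which is absurd.

\vskip .08in
For 4) we have $w=1/|b|$, and we may assume that $k_1>0>k_2$. We show that a virtual solution with $\eps=1$ exists if and only if $wx_1>k_1x_2$. The case $\eps=-1$ follows by reversing the orientation and exchanging the pieces.

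If $wx_1>k_1x_2$, then
$$a_1=\frac{|k_2|x_1+wx_2}{k_1|k_2|+w^2},\qquad a_2=\frac{wx_1-k_1x_2}{k_1|k_2|+w^2},\qquad y=-wa_1a_2$$
is a rational balanced pair. Conversely, let $(l_1,l_2)$ be distributed according to a virtual solution with $\eps=1$. Multiply the equation at the vertex $i$ by $l_i$, take expectations, and subtract. The mixed terms cancel, and
$$k_1\E\,l_1^2+|k_2|\,\E\,l_2^2=x_1\E|l_1|-x_2\E|l_2|.$$
Hence $k_1(\E|l_1|)^2<x_1\E|l_1|$, that is, $\E|l_1|<x_1/k_1$. Multiplying the equation at the second vertex by $\sgn(l_2)$ and taking expectations gives $x_2<w\,\E|l_1|$. Therefore $k_1x_2<wx_1$.
\end{proof}

\section{Generalizations}

\noindent{\bf 1) Manifolds without hyperbolic pieces.} Together with the geometric cases, Theorem \ref{always} gives a full classification.

\begin{corollary}
Let $M$ be a closed $3$-manifold whose orientation cover has no hyperbolic piece in its geometric decomposition. Then $M$ has a finite cover with an Anosov flow if and only if it is aspherical and is not modelled on $\R^3$, Nil or $\mathbb H^2\times\R$.
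\end{corollary}

\begin{proof}
A $3$-manifold with an Anosov flow is aspherical, and its fundamental group has exponential growth \cite{PT}. This excludes $\R^3$ and Nil. Ghys's theorem on circle bundles \cite{Gh} excludes $\mathbb H^2\times\R$. A Sol manifold is finitely covered by the mapping torus of an Anosov map. An $\widetilde{SL}_2$ manifold is commensurable with the unit tangent bundle of a hyperbolic surface. In the remaining cases the orientation cover is a graph manifold.
\end{proof}

\noindent{\bf 2) What is not decided here.} Theorem \ref{criterion} applies to every graph manifold, but we have no bound on the size of the supports of a virtual solution. So it does not yield an algorithm for the exceptional manifolds which are not covered by parts 3) and 4) of Theorem \ref{main}. Our arguments also do not treat manifolds with a hyperbolic piece.

{\footnotesize
\begin{thebibliography}{BBMY}

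\bibitem[Ba1]{Ba1} T. Barbot, {\em Flots d'Anosov sur les vari\'et\'es graph\'ees au sens de Waldhausen}, Ann. Inst. Fourier {\bf 46} (1996), 1451--1517.

\bibitem[Ba2]{Ba2} T. Barbot, {\em Plane affine geometry and Anosov flows}, Ann. Sci. \'Ecole Norm. Sup. {\bf 34} (2001).

\bibitem[BF1]{BF1} T. Barbot and S. Fenley, {\em Pseudo-Anosov flows in toroidal manifolds}, Geom. Topol. {\bf 17} (2013).

\bibitem[BF2]{BF2} T. Barbot and S. Fenley, {\em Free Seifert pieces of pseudo-Anosov flows}, Geom. Topol. {\bf 25} (2021).

\bibitem[BP]{BP} T. Barthelm\'e and N. Paulet, {\em Uniqueness of gluings and virtual finiteness of pseudo-Anosov flows on graph manifolds}, arXiv:2608.13526.

\bibitem[BBMY]{BBMY} F. B\'eguin, C. Bonatti, B. Ma and B. Yu, {\em Construction of Anosov flows on fibered hyperbolic $3$-manifolds}, arXiv:2603.06105.

\bibitem[BK]{BK} S. Buyalo and V. Kobelskii, {\em Geometrization of graph-manifolds II. Isometric geometrization}, St. Petersburg Math. J. {\bf 7} (1996).

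\bibitem[BS]{BS} S. Buyalo and P. Svetlov, {\em Topological and geometric properties of graph-manifolds}, St. Petersburg Math. J. {\bf 16} (2005).

\bibitem[CP]{CP} A. Clay and T. Pinsky, {\em Graph manifolds that admit arbitrarily many Anosov flows}, arXiv:2006.09101.

\bibitem[Fe]{Fe} S. Fenley, {\em Anosov flows in $3$-manifolds}, Ann. of Math. {\bf 139} (1994), 79--115.

\bibitem[FH]{FH} P. Foulon and B. Hasselblatt, {\em Contact Anosov flows on hyperbolic $3$-manifolds}, Geom. Topol. {\bf 17} (2013).

\bibitem[Gh]{Gh} \'E. Ghys, {\em Flots d'Anosov sur les $3$-vari\'et\'es fibr\'ees en cercles}, Ergodic Theory Dynam. Systems {\bf 4} (1984).

\bibitem[HT]{HT} M. Handel and W. Thurston, {\em Anosov flows on new three manifolds}, Invent. Math. {\bf 59} (1980).

\bibitem[KL]{KL} M. Kapovich and B. Leeb, {\em $3$-manifold groups and nonpositive curvature}, Geom. Funct. Anal. {\bf 8} (1998).

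\bibitem[Le]{Le} J. Lewowicz, {\em Lyapunov functions and topological stability}, J. Differential Equations {\bf 38} (1980).

\bibitem[LW]{LW} J. Luecke and Y.-Q. Wu, {\em Relative Euler number and finite covers of graph manifolds}, in Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997.

\bibitem[Ma]{Ma} T. Marty, {\em Skewed Anosov flows in dimension $3$ are Reeb-like}, J. Eur. Math. Soc.

\bibitem[Ne]{Ne} W. Neumann, {\em Commensurability and virtual fibration for graph manifolds}, Topology {\bf 36} (1997).

\bibitem[PT]{PT} J. Plante and W. Thurston, {\em Anosov flows and the fundamental group}, Topology {\bf 11} (1972).

\bibitem[Sa]{Sa} F. Salmoiraghi, {\em Surgery on Anosov flows using bi-contact geometry}, Ergodic Theory Dynam. Systems (2025).

\bibitem[Sv]{Sv} P. Svetlov, {\em Non-positively curved graph manifolds are virtually fibered over the circle}, J. Math. Sci. {\bf 119} (2004).

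\bibitem[Wo]{Wo} M. Wojtkowski, {\em Magnetic flows and Gaussian thermostats on manifolds of negative curvature}, Fund. Math. {\bf 163} (2000).

\end{thebibliography}
}

\end{document}
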